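\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[A universal bound and a Liouville theorem]
{A universal bound and a Liouville theorem for nonnegative solutions of the
six dimensional energy-critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35K58, Secondary 35B40, 35B45, 35B53}
\keywords{Energy-critical heat equation, A priori estimate, Liouville theorem, Infinite-time blow-up.}

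\begin{abstract}
We prove that every nonnegative global solution of $\partial_tu=\Delta u+u^2$ in $\R^6$
satisfies $\|u(t)\|_\infty\le C\|u(0)\|_\infty$ with an absolute constant $C$.
No symmetry, spatial decay or energy bound is assumed.
Hence infinite-time blow-up in dimension six requires a change of sign.
If the initial value tends to zero at infinity, the solution converges uniformly
to zero or to a single Aubin--Talenti bubble.
Both results rest on a Liouville theorem at the Sobolev exponent:
a bounded nonnegative entire solution is either stationary or connects a bubble to zero.
The proof compares the flux of energy with the rate at which a positive
background forces a bubble to expand.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the long-time behavior of the Cauchy problem
\begin{equation}\label{eq:CP}
\left\{
\begin{aligned}
	&\partial_t u=\Delta u+|u|^{\frac{4}{n-2}}u &&\mbox{ in }\R^n\times(0,\infty),\\
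	&u(\cdot,0)=u_0\in L^\infty(\R^n), &&
\end{aligned}
\right.
\end{equation}
with $n\ge3$. The power is the Sobolev exponent $p_S=(n+2)/(n-2)$.
A basic question on $\partial_tu=\Delta u+u^p$ is whether a nonnegative solution
that exists for all time must remain bounded.
For $p<p_S$ it must, with a bound depending only on $\|u_0\|_\infty$.
See Giga \cite{Gi86} for bounded domains and Quittner \cite{Qu21} for $\R^n$,
where the bound comes from a Liouville theorem for entire solutions.
For $p>p_S$ there are unbounded global solutions on $\R^n$ \cite{PY03,PY14}.
For $p=p_S$ a global solution may concentrate along the scaling family of steady states,
and in bounded domains this does happen \cite{CDM20,GV97}.

On the whole space the critical case depends on the dimension.
Fila and King \cite{FK12} predicted that, for positive radial data decaying like a power
faster than $|x|^{-(n-2)/2}$, infinite-time blow-up occurs only for $n=3,4$.
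Solutions with the predicted rates were built in \cite{DMW20,LWZZ24,WZZ24,WZ25}.
The classification results of \cite{JK26,KM25} assume radial symmetry and a bound in $\dot H^1$,
and those of \cite{CMR17,Ha26,KM26} assume closeness to one or several bubbles.
Wang and Wei \cite{WW21} excluded finite-time type II blow-up of nonnegative solutions for $n\ge7$.
For general data little is known. Even in the radially decreasing class,
\cite[Table 1]{Qu17} leaves open whether a threshold solution can do anything
other than decay, converge or grow up; see also \cite{QS25}.

In dimension six the tail of $u_0$ has a strong effect on the size of the solution.
Harada \cite{Ha25} found decaying, unbounded and oscillating solutions in the energy class.
Hisa, Takahashi and Zhanpeisov \cite{HTZ26} treated tails of order $|x|^{-2}$
and obtained solutions with $\|u(t)\|_\infty$ comparable to $t^{-5A/2}$ for small $A\neq0$.
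In both papers the unbounded solutions change sign.
One may ask whether some other tail, or some nonradial arrangement of bubbles,
produces infinite-time blow-up with $u\ge0$. We show that this is impossible,
and we describe the limit of the solution.

Solutions are classical and bounded on compact time intervals.
They are called global, ancient or entire if their time interval is unbounded above,
unbounded below or equal to $\R$. For $n=6$ the bubbles are
\[
	U_{\xi,\lambda}(x):=\lambda^{-2}U\Big(\frac{x-\xi}{\lambda}\Big),\qquad
	U(y):=\frac{24}{(1+|y|^2)^2},\qquad \xi\in\R^6,\ \lambda>0.
\]
We write $B(x,r)$ for a ball, $B_r:=B(0,r)$ and $\jy:=(1+|y|^2)^{1/2}$.
The letters $c,C$ and the symbol $\lesssim$ refer to absolute constants unless stated otherwise.
A dyadic number is one of $1,2,4,\dots$.

Our first result is the following bound.

\begin{theorem}\label{thm:A}
Let $n=6$. There is a constant $C_*$ such that every nonnegative global solution
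of \eqref{eq:CP} satisfies
\[
	\|u(t)\|_\infty\le C_*\|u(s)\|_\infty\quad\mbox{ for all }0\le s\le t<\infty.
\]
\end{theorem}

\begin{theorem}\label{thm:B}
Let $n=6$ and let $u$ be a nonnegative global solution of \eqref{eq:CP}
with $u_0(x)\to0$ as $|x|\to\infty$.
Then $u(t)$ converges uniformly, as $t\to\infty$, to $0$ or to a bubble.
The limit is $0$ if $\int_{\R^6}u_0(x)(1+|x|)^{-4}dx=\infty$.
\end{theorem}

Both theorems are deduced from a Liouville theorem.

\begin{theorem}\label{thm:C}
Let $u\not\equiv0$ be a bounded nonnegative solution of $\partial_tu=\Delta u+u^2$ in $\R^6\times\R$.
Then $u(t)$ converges uniformly to a bubble as $t\to-\infty$.
Either $u$ is equal to this bubble for all $t$, or $\|u(t)\|_\infty\to0$ as $t\to\infty$.
\end{theorem}

The bound in Theorem \ref{thm:A} fails for $n=3,4$ \cite{DMW20,WZZ24},
for sign-changing solutions with $n=6$ \cite{Ha25,HTZ26},
and in bounded domains \cite{CDM20}.
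By continuous dependence, it implies that the nonnegative data of global solutions
form a closed subset of $L^\infty(\R^6)$.
In particular, every threshold solution is global and bounded.
Theorem \ref{thm:B} settles the question from \cite{Qu17} mentioned above for $n=6$.
It also shows that the decay of the positive solutions in \cite{HTZ26} is a general fact:
every nonnegative global solution with $|x|^2u_0(x)\to\ell>0$ tends to zero.
Theorem \ref{thm:C} is a parabolic counterpart of the theorem of Caffarelli, Gidas and Spruck \cite{CGS89},
and a critical counterpart of \cite{Qu21}.
Its second alternative does occur \cite{FY11}; we do not study the uniqueness of such connections.
Our proofs use $n=6$ (see Remark \ref{rem:six}), and we make no claim for $n=5$ or $n\ge7$.

The main difficulty is that a bounded solution can contain arbitrarily many bubbles at many scales,
so there is no decomposition to start from. We use two estimates that need none.
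The first bounds the flux of energy at scale $\rho$ in terms of $\rho^{-4}\int u^2$,
rather than the usual $\rho^{-2}\int|\nabla u|^2$.
The second says that a bubble in a nonnegative solution expands at a rate at least
proportional to the background around it. It is a one-sided form of the law
$\dot\lambda=\frac54\theta\lambda$ of \cite{Ha25,HTZ26}, where $\theta$ is the background,
and it requires closeness to the bubble only on a fixed ball.
A bubble in a bounded solution cannot keep shrinking backward in time, and this limits the total flux.
We apply both estimates to an ancient solution that maximizes a Morrey-type norm of the energy.

Several tools are borrowed. We use the monotonicity formula of Giga and Kohn \cite{GK85}
and a doubling argument in the manner of \cite{PQS07}.
The flux estimate starts from Obata's identity \cite{Ob71};
weighting that identity with powers of a $P$-function is an idea from
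the elliptic classification theory \cite{CFP24,Ou22}.
Improving a growth bound for Gaussian energies step by step is also the strategy of \cite{Qu21},
although the mechanism here is different.

The sections are arranged as follows.
Section \ref{sec:class} introduces a compact class of ancient solutions.
The flux estimate is proved in Section \ref{sec:flux} and the expansion estimate in Section \ref{sec:mod}.
Section \ref{sec:diss} shows that ancient solutions have finite total dissipation.
The three theorems are proved in Section \ref{sec:main}.
Appendix \ref{sec:over} summarizes the extremal argument and the order of the constants.

\section{Ancient solutions and Gaussian energies}\label{sec:class}
From now on $n=6$ and $u\ge0$, and we write
\[
	f:=\partial_tu=\Delta u+u^2 .
\]
The equation is invariant under $u\mapsto r^2u(rx,r^2t)$.
By \cite{CGS89}, every nonzero nonnegative steady state is a bubble. Set
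\[
	G_r(x):=e^{-\frac{|x|^2}{4r^2}},\qquad
	\Theta_r[w]:=\int_{\R^6}G_r\Big(\frac12|\nabla w|^2-\frac13w^3+\frac{w^2}{2r^2}\Big)dx .
\]
For $t_1<t_2<T$ and $r(t)=\sqrt{T-t}$, the formula of \cite{GK85} reads
\begin{equation}\label{eq:GK}
	\Theta_{r(t_1)}[u(t_1)]-\Theta_{r(t_2)}[u(t_2)]
	=\int_{t_1}^{t_2}\!\!\int G_{r(t)}\Big(f-\frac{2u+x\cdot\nabla u}{2(T-t)}\Big)^2dxdt .
\end{equation}
For a smooth, rapidly decaying weight $\eta$, integration by parts gives
\begin{equation}\label{eq:test}
	\int\eta|\nabla u|^2=\int\eta(u^3-uf)+\frac12\int u^2\Delta\eta .
\end{equation}
In particular,
\begin{equation}\label{eq:Theta}
	\Theta_r[u]=\frac16\int G_ru^3-\frac12\int G_ruf
	+\int u^2\Big(\frac{\Delta G_r}{4}+\frac{G_r}{2r^2}\Big).
\end{equation}

Let $\cA$ be the set of solutions on $\R^6\times(-\infty,0]$ with $0\le u\le1$ such that
\begin{equation}\label{eq:A}
	r^2e^{r^2\Delta}u(t)\le1,\qquad \Theta_r[\zeta\,u(x_0+\cdot,t)]\ge0
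\end{equation}
for all $t\le0$, $r>0$, $x_0\in\R^6$, and all smooth $\zeta$ with $0\le\zeta\le1$
that are constant outside a compact set.

\begin{lemma}\label{lem:global}
A nonnegative global solution satisfies \eqref{eq:A} at every time after the initial one.
\end{lemma}

\begin{proof}
Let $T=t+r^2$. By Jensen's inequality, $y(s)=(e^{(T-s)\Delta}u(s))(x)$ satisfies $y'\ge y^2$.
Since $y$ is finite on $[t,T]$, we get $y(t)\le r^{-2}$.
Next take $x_0=0$. The solution $\tilde u$ with $\tilde u(t)=\zeta u(t)$ lies below $u$, so it is global.
Hence $\Theta_{\sqrt{T-s}}[\tilde u(s)]\to0$ as $s\to T$, and \eqref{eq:GK} gives the second inequality.
\end{proof}

By parabolic regularity, all derivatives of elements of $\cA$ are uniformly bounded,
and $\cA$ is compact in $C^\infty_{\rm loc}$.
It is invariant under spatial translations and under $u\mapsto u(\cdot,\cdot-s)$ for $s>0$.
Its nonzero elements are positive. By Lemma \ref{lem:global}, $\cA$ contains every limit of
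global solutions that are bounded by $1$ on $\R^6\times[-T_k,0]$ with $T_k\to\infty$.
The first inequality in \eqref{eq:A} implies
\begin{equation}\label{eq:L1}
	\int_{B(x_0,r)}u(t)\le Cr^4 .
\end{equation}

The next lemma says that the energy of a small ball cannot be cancelled at larger scales.

\begin{lemma}\label{lem:lower}
For $u\in\cA$, $t\le0$ and $r'\ge r>0$,
\begin{align}
	&\Theta_{r'}[u(t)]\ge\frac16\int_{B_r}G_{r'}u^3-\int_{B_{2r}}\big(u|f|+Cr^{-2}u^2\big),\label{eq:lower}\\
	&r^{-2}\int_{B_{2r}}u^2\le C\big(1+r\|f\|_{L^2(B_{4r})}\big).\label{eq:L2}
\end{align}
\end{lemma}

\begin{proof}
Take $\zeta=0$ on $B_r$ and $\zeta=1$ outside $B_{2r}$, with $|\nabla^k\zeta|\lesssim r^{-k}$.
By \eqref{eq:A}, $\Theta_{r'}[u]\ge\Theta_{r'}[u]-\Theta_{r'}[\zeta u]$.
Expand this difference and use \eqref{eq:test} with $\eta=G_{r'}(1-\zeta^2)$.
The coefficient of $G_{r'}u^3$ is
\[
	\tfrac12(1-\zeta^2)-\tfrac13(1-\zeta^3)=\tfrac16(1-\zeta)^2(1+2\zeta)\ge0,
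\]
and the other terms are bounded by the last integral in \eqref{eq:lower}.
For \eqref{eq:L2}, integrate $u^2=f-\Delta u$ against a cutoff function and use \eqref{eq:L1}.
\end{proof}

\section{Flux of energy}\label{sec:flux}
This section is elliptic. Here and in Section \ref{sec:diss} we put $\gamma:=3/7$.

\begin{proposition}\label{pro:flux}
Let $0\le u\in C^3(\overline{B_4})$ and $f=\Delta u+u^2$. Set
\[
	M:=\|u\|_{L^2(B_4)},\qquad F:=\|f\|_{L^2(B_4)},\qquad P:=1+\int_{B_4}u^3 .
\]
For every $\epsilon>0$ there is $C_\epsilon$, depending only on $\epsilon$, such that
\[
	\Big|\int fX\cdot\nabla u\Big|\le\epsilon F^2+C_\epsilon P^{\gamma/2}(MF+M^2)
\]
for all vector fields $X\in C^2_c(B_1)$ with $\|X\|_{C^2}\le1$.
\end{proposition}

The proof uses the bubble that agrees with $u$ to first order at a given point.
For $u>0$ define
\begin{gather*}
	v:=(6/u)^{1/2},\quad p:=\nabla v,\quad z:=|p|^2,\quad Q:=\frac{1+z}{2v},\quad
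	\lambda:=\frac1Q,\quad \xi:=x-\lambda p,\\
	H:=\nabla^2v-QI,\qquad h:=\operatorname{tr}H,\qquad \sT:=v^{-5}(H-hI).
\end{gather*}
If $u$ is a bubble, then $H=0$ and $(\xi,\lambda)$ are its parameters.
In general $\lambda\le2v$ and $|x-\xi|^2=\lambda^2z\le2\lambda v$.

\begin{lemma}\label{lem:id}
We have $f=-12v^{-3}h$, $\nabla Q=Hp/v$, $|\nabla\xi|\le\lambda|H|$ and
\begin{equation}\label{eq:obata}
	\dv\sT=\frac{5}{144}f\nabla u,\qquad
	\dv(\sT p)=v^{-5}(|H|^2-h^2)+\frac52v^{-6}(z-1)h .
\end{equation}
\end{lemma}

\begin{proof}
The formulas for $f$ and $\nabla Q$ follow by differentiation. They give
\[
	\nabla\xi=-\lambda\Big(I-\frac{2p\otimes p}{1+z}\Big)H ,
\]
and the matrix in parentheses has operator norm $1$.
Since $\dv H=\nabla h+5\nabla Q$, we have $\dv(H-hI)=5Hp/v$.
Hence $\dv\sT=5v^{-6}hp$, while $f\nabla u=144v^{-6}hp$.
Finally, $\dv(\sT p)=p\cdot\dv\sT+\sT:(H+QI)$.
\end{proof}

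\begin{proof}[Proof of Proposition \ref{pro:flux}]
We may assume $M>0$ and $\epsilon<1/4$.
It suffices to prove the estimate with $C\epsilon$ in place of $\epsilon$.

\emph{Step 1: regularization.}
Let $K_0\ge1$ be an absolute constant, fixed in Step 4. Put
\[
	\Lambda:=\min\{K_0M,\ \epsilon^2/(6K_0)\},\qquad \sigma:=6\Lambda^2/\epsilon^2,\qquad F_1:=F+M .
\]
Then $\sigma\le\Lambda/K_0\le\min\{M,1\}$.
Replacing $u$ by $u+\sigma$ adds $2\sigma u+\sigma^2$ to $f$. It changes the integral to be estimated by
$-\int(\sigma u^2+\sigma^2u)\dv X=O(M^2)$.
We make this replacement and keep the letters $u,f$. On $B_4$ we now have
\begin{equation}\label{eq:reg}
	\|u\|_2\lesssim M,\qquad\|f\|_2\lesssim F_1,\qquad\int u^3\lesssim P,\qquad\Lambda v\le\epsilon,
\end{equation}
with constants independent of $K_0$.

\emph{Step 2: a weighted Obata estimate.}
Let $g:=(1+\Lambda Q)^{\gamma-1}$. We claim that
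\begin{equation}\label{eq:O}
	\mathcal O:=\Lambda\int_{B_2}g\,v^{-5}|H|^2\le C\epsilon F_1^2+C_\epsilon P^{\gamma/2}MF_1 .
\end{equation}
Take a cutoff $\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ on $B_2$.
Multiply the second identity in \eqref{eq:obata} by $\zeta^2g$ and integrate by parts.
The terms quadratic in $H$ are $\zeta^2gv^{-5}$ times
\[
	|H|^2-h^2-k\big(|Hp|^2-h\,p\cdot Hp\big),\qquad k:=\frac{(1-\gamma)\Lambda}{(1+\Lambda Q)v}.
\]
Here $0\le kz\le2(1-\gamma)=8/7$.
The trace-free part $E$ of $H$ satisfies $|Ep|^2\le\frac56z|E|^2$, and $\frac87\cdot\frac56<1$.
So this expression is at least $c|H|^2-Ch^2$. Since $|z-1|/(2v)\le Q$, we obtain
\[
	\mathcal O\lesssim\Lambda\int_{B_3}g\,v^{-5}\big(h^2+Q|h|+z\big).
\]
Now $v^{-5}h^2\lesssim vf^2$, $v^{-5}|h|\lesssim u|f|$, $v^{-5}z\lesssim Qu^2$ and
$\Lambda Qg\le(\Lambda Q)^\gamma$. Therefore
\[
	\mathcal O\lesssim\epsilon F_1^2+F_1I_{2\gamma}^{1/2}+I_\gamma,\qquad
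	I_s:=\int_{B_3}(\Lambda Q)^su^2 .
\]
We have $Qu^2\lesssim u^{5/2}+u^{-1/2}|\nabla u|^2$.
Testing $\Delta u+u^2=f$ with $u^{1/2}$ times a cutoff, and using $u^{-1/2}\lesssim v$, we find
\[
	I_1\lesssim\Lambda\int_{B_4}\big(u^{5/2}+vu|f|+vu^2\big)\lesssim M^2P^{1/2}+MF_1 .
\]
By H\"older's inequality, $I_s\lesssim M^2P^{s/2}+M^{2-s}F_1^s$ for $0\le s\le1$. Thus
\[
	\mathcal O\lesssim\epsilon F_1^2+P^{\gamma/2}MF_1+M^{1-\gamma}F_1^{1+\gamma},
\]
and Young's inequality gives \eqref{eq:O}.

\emph{Step 3: freezing the vector field.}
Let $\psi:=\psi_0(\lambda/\Lambda)$, where $\psi_0$ is smooth, $0\le\psi_0\le1$,
$\psi_0=0$ on $[0,1]$ and $\psi_0=1$ on $[2,\infty)$. Put
\[
	\tilde X(x):=X(\xi)+\psi^2\big(X(x)-X(\xi)\big).
\]
Where $\lambda\le2\Lambda$ we have $|x-\xi|^2\le4\epsilon<1$ and $\lambda\le3\Lambda g$.
In particular, $\tilde X$ is supported in $B_2$. Since $|x-\xi||\nabla u|=2u\lambda z/v\le4u$,
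\[
	\Big|\int f(X-\tilde X)\cdot\nabla u\Big|\lesssim MF_1 .
\]
By Lemma \ref{lem:id}, $|\nabla\psi|\lesssim\Lambda|H||p|/v$, and $\nabla\psi=0$ unless
$\Lambda\le\lambda\le2\Lambda$. Hence
\[
	|\nabla\tilde X-\psi^2\nabla X|\lesssim\Lambda g|H|,\qquad
	u^2|\nabla\psi|^2\lesssim\Lambda g\,v^{-5}|H|^2 .
\]
The first identity in \eqref{eq:obata} now gives
\[
	\Big|\int f\tilde X\cdot\nabla u\Big|=\frac{144}{5}\Big|\int\sT:\nabla\tilde X\Big|
	\lesssim\mathcal O+\Big|\int\psi^2\,\sT:\nabla X\Big| .
\]
In terms of $u$, we have $\sT=-\frac1{72}u\nabla^2u+O(|\nabla u|^2+u^3+u|f|)$.
Integrating the first term by parts, we conclude that
\begin{equation}\label{eq:step3}
	\Big|\int fX\cdot\nabla u\Big|\lesssim\mathcal O+MF_1+\int_{B_1}\psi^2\big(|\nabla u|^2+u^3\big).
\end{equation}

\emph{Step 4: the region of large $\lambda$.}
Let $w:=\zeta_1\psi u$, where $\zeta_1\in C_c^\infty(B_2)$ is a cutoff equal to $1$ on $B_1$. Then
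\[
	\int|\nabla w|^2=\int uw^2-\int\zeta_1^2\psi^2uf+\int u^2|\nabla(\zeta_1\psi)|^2
	\le\int uw^2+C(\mathcal O+MF_1).
\]
Where $\psi\ne0$ we have $v\ge\Lambda/2$, and so $u\le24\Lambda^{-2}$.
If $\Lambda=\epsilon^2/(6K_0)$, this gives $\int uw^2\le C_\epsilon M^2$.
If $\Lambda=K_0M$, then $\int_{\{\psi\ne0\}}u^3\le CK_0^{-2}$ by \eqref{eq:reg}.
We fix $K_0$ so large that the H\"older and Sobolev inequalities then yield
$\int uw^2\le\frac12\int|\nabla w|^2$.
In both cases the last integral in \eqref{eq:step3} is at most $C(\mathcal O+MF_1)+C_\epsilon M^2$.
Together with \eqref{eq:O}, this proves the proposition.
\end{proof}

\section{Expansion of a bubble}\label{sec:mod}
Given $(\xi,\lambda)$, we write $y=(x-\xi)/\lambda$ and $\varepsilon(y):=\lambda^2u(x,t)-U(y)$. Set
\[
	\beta_0:=\frac{2(|y|^2-1)}{|y|^2+1},\qquad\beta_i:=\frac{4y_i}{|y|^2+1}\quad(1\le i\le6).
\]
The functions $U\beta_a$ are the derivatives of $U_{\xi,\lambda}$ with respect to $\lambda$ and $\xi_i$ at $(0,1)$.
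They span the kernel of $\Delta+2U$ in $\dot H^1(\R^6)$ \cite{BE91}.
Fix a radial cutoff $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$.
A \emph{track} is a $C^1$ curve $(\xi(t),\lambda(t))$ along which
\begin{equation}\label{eq:track}
	\int\varepsilon\chi U\beta_a\,dy=0\quad(0\le a\le6),\qquad\|\varepsilon\|_{C^1(B_K)}\le K^{-5}.
\end{equation}
The large constant $K$ is fixed in Proposition \ref{pro:mod}.
The matrix $\int\chi U^2\beta_a\beta_b$ is diagonal and invertible,
so the implicit function theorem has the following consequences.
\begin{itemize}
\item[(T1)] If $u(t)$ is close enough to a bubble in $C^1$ on a large ball, in the units of that bubble,
then \eqref{eq:track} has a unique solution near its parameters, depending smoothly on $u(t)$.
A track can be continued uniquely as long as the inequality in \eqref{eq:track} is strict.
\item[(T2)] If \eqref{eq:track} holds and $u(t)$ is itself a bubble, then $\varepsilon=0$.
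\end{itemize}

\begin{proposition}\label{pro:mod}
There is $K$ with the following property. Let $u$ be a bounded positive solution on
$\R^6\times[t_1-\tau,t_2]$ for some $\tau>0$, with a track on $[t_1,t_2]$.
Then there are $C^1$ functions $\Psi(t)\in\R$ and $\Xi(t)\in\R^6$ such that
\begin{align}
	&|\Psi-\log\lambda|+\lambda^{-1}|\Xi-\xi|\le\tfrac1{10},\label{eq:m1}\\
	&\dot\Psi\ge0,\qquad|\dot\Xi|\le C\lambda\dot\Psi,\label{eq:m2}\\
	&\inf_{B(\xi,\rho)}u\le C\big(\dot\Psi+\lambda^2\rho^{-4}\big)\quad\mbox{ for all }\rho>0.\label{eq:m3}
\end{align}
The values $\Psi(t),\Xi(t)$ depend only on $u(t),\xi(t),\lambda(t)$,
and the left-hand side of \eqref{eq:m1} tends to $0$ if $\varepsilon\to0$ in $C^1_{\rm loc}$.
\end{proposition}

Since $\lambda$ is comparable to $e^\Psi$, it follows that
\begin{equation}\label{eq:m4}
	\lambda(t)\le2\lambda(t'),\qquad|\xi(t)-\xi(t')|\le C\lambda(t')\quad\mbox{ for }t\le t'.
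\end{equation}

Nothing is assumed about $u$ outside $B(\xi,K\lambda)$ except positivity.
To handle that region we replace $\varepsilon/U$ by a bounded concave function of it. Let
\begin{gather*}
	w:=1+\frac\varepsilon U>0,\qquad s:=g(w),\qquad g(w):=\frac{2(w-1)}{w+1}\in(-2,2),\\
	\mathfrak m:=|g''(w)|U^2|\nabla w|^2+\frac12U^3s^2,\qquad\cM:=\int_{\R^6}\mathfrak m\,dy .
\end{gather*}
Direct computation gives
\begin{equation}\label{eq:g}
	g'(w)(w^2-w)-s=\frac{s^2}2,\qquad s-wg'(w)=-1+s+\frac{s^2}4,\qquad (g')^2\le2|g''| .
\end{equation}

We first check that the integrals below converge.
The solution $u$ is comparable to the heat flow of $u(t-\tau)$ on $[t-\tau,t]$.
By H\"older's inequality, its supremum over a small backward cylinder at $(x,t)$ is at most
a constant times $u(x,t)^{9/10}$.
Interior estimates then bound $|\nabla u|+|f|$ by a constant times $u^{9/10}$.
Hence $\mathfrak m$, $U^2|\nabla s|$ and $Ug'(w)|f|$ are $O(U^{9/5})$ as $|y|\to\infty$.
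This justifies the differentiations and integrations by parts that follow;
the constants in these bounds are not used otherwise.

\begin{lemma}\label{lem:M}
Assume \eqref{eq:track} with $(\xi,\lambda)=(0,1)$. If $K$ is large, then
\begin{gather}
	\int\jy^{-2}U^2s^2+\int_{B_K}\big(|\nabla\varepsilon|^2+\jy^{-2}\varepsilon^2\big)\lesssim\cM,\label{eq:hardy}\\
	T:=\int U^2\big(s^2+\jy^{-1}|s|\big)\lesssim\cM^{1/2},\qquad
	\inf_{B_\rho}u\lesssim\cM+\rho^{-4}.\label{eq:cap}
\end{gather}
Moreover, there is an absolute constant $K_1\ge2$ such that for $K\ge K_1$,
\begin{equation}\label{eq:core}
	\int_{B_2}\mathfrak m\le\frac16\cM+K_1\|f\|_{L^2(B_{K_1})}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Multiply $\dv(\jy^{-10}y)=-4\jy^{-10}+10\jy^{-12}$ by $s^2$ and integrate by parts. This gives
$\int\jy^{-2}U^2s^2\lesssim\int(U^2|\nabla s|^2+U^3s^2)\lesssim\cM$.
On $B_K$ we have $|w-1|\le1/2$, and \eqref{eq:hardy} follows.

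For $r\ge1$, \eqref{eq:hardy} and $|s|\le2$ give $\int U^2s^2\lesssim r^2\cM+r^{-2}$.
Choosing $r=\max\{1,\cM^{-1/4}\}$ bounds the first part of $T$.
The second part is bounded by the Cauchy--Schwarz inequality, as $U\in L^2$.
Next let $\theta=\inf_{B_\rho}u\le25$, and define $r$ by $3U=\theta$ on $|y|=r$.
Then $r\ge1/2$ and $\theta$ is comparable to $r^{-4}$.
If $2r>\rho$, then $\theta\lesssim\rho^{-4}$.
Otherwise $s\ge1$ on $r\le|y|\le2r$, and \eqref{eq:hardy} gives $r^{-4}\lesssim\cM$.

Suppose that \eqref{eq:core} fails with $K_1=k$ for functions $u_k$ and all large $k$.
Put $b_k^2=\int_{B_2}\mathfrak m$. Then $\cM\le6b_k^2$ and $\|f\|_{L^2(B_k)}=o(b_k)$.
By \eqref{eq:hardy} and the equation $\Delta\varepsilon+2U\varepsilon=f-\varepsilon^2$,
the functions $\varepsilon_k/b_k$ are bounded in $H^2_{\rm loc}$.
A subsequence converges in $H^1_{\rm loc}$ to an element of the kernel of $\Delta+2U$ in $\dot H^1$.
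By orthogonality the limit is zero. This contradicts $b_k^2\lesssim\|\varepsilon_k\|^2_{H^1(B_2)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:mod}]
Take $K\ge2K_1$. Until $K$ is fixed, all constants are independent of it.
Put $c_a:=\int U^2\beta_a^2$ and $\chi_K:=\chi(y/K)^2$, and define
\begin{gather*}
	J_0:=\lambda^{-2}\int\beta_0U^2s\,dy,\qquad J_i:=\lambda\int\beta_iU^2s\,dy,\\
	\mathcal E:=\int\chi_K\Big(\frac12|\nabla\varepsilon|^2-U\varepsilon^2-\frac13\varepsilon^3\Big)dy,\qquad
	\ell:=\Big(\lambda^{-2}-\frac{2J_0}{c_0}\Big)^{-1/2},\qquad\Xi_i:=\xi_i+\frac{J_i}{c_i}.
\end{gather*}
By \eqref{eq:track}, $\int U^2|s|\lesssim K^{-2}$ and $|\mathcal E|\lesssim K^{-4}$.
By scaling and translation, it suffices to compute derivatives at a time when $(\xi,\lambda)=(0,1)$.
Write $Z=(\lambda,\xi)$ with $Z_0=\lambda$ and $Z_i=\xi_i$, and let $\dot U=U\sum_a\beta_a\dot Z_a$.
Differentiating the orthogonality conditions gives
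\begin{equation}\label{eq:Zdot}
	|\dot Z|\lesssim\|f\|_{L^2(B_1)}.
\end{equation}

We have $Uf=\dv(U^2\nabla w)+U^3(w^2-w)$ and $\dv(U^2\nabla\beta_a)=-U^3\beta_a$.
With \eqref{eq:g}, integration by parts yields
\[
	\int\beta_aUg'(w)f=\int\beta_a\mathfrak m .
\]
Write $J_0=\lambda^{-4}\int\beta_0U_{\xi,\lambda}^2s\,dx$ and $J_i=\lambda^{-1}\int\beta_iU_{\xi,\lambda}^2s\,dx$,
and differentiate at fixed $x$, using
\[
	\partial_t(U_{\xi,\lambda}s)=g'(w)f+\big(-1+s+s^2/4\big)\dot U .
\]
The result is
\begin{equation}\label{eq:Jdot}
	\dot J_a=\int\beta_a\mathfrak m-c_a\dot Z_a+O(|\dot Z|T).
\end{equation}
Indeed, the only term linear in $s$ that does not visibly carry a factor $\jy^{-1}$
is the one with $\dot\lambda$ in $\dot J_0$.
It equals $\dot\lambda\int U^2s\,(2\beta_0^2-4\beta_0-y\cdot\nabla\beta_0)$,
and the bracket is $O(\jy^{-2})$.

Since $\beta_0\ge1$ outside $B_2$ and $\beta_0\ge-2$, we have
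$\int\beta_0\mathfrak m\ge\cM-3\int_{B_2}\mathfrak m$.
Lemma \ref{lem:M}, \eqref{eq:Zdot} and \eqref{eq:Jdot} now give
\begin{equation}\label{eq:elldot}
	\frac{d}{dt}\log\ell\ge c\cM-C_0\|f\|^2_{L^2(B_{K_1})},\qquad
	|\dot\Xi|\lesssim\cM+\|f\|^2_{L^2(B_{K_1})}.
\end{equation}

It remains to absorb the terms containing $f$. Because $(\Delta+2U)\dot U=0$,
\begin{align*}
	\dot{\mathcal E}={}&-\int\chi_Kf^2-\int f\nabla\varepsilon\cdot\nabla\chi_K
	+\int\varepsilon\nabla\dot U\cdot\nabla\chi_K\\
	&+\int\partial_t\chi_K\Big(\frac12|\nabla\varepsilon|^2-U\varepsilon^2-\frac13\varepsilon^3\Big),
\end{align*}
where $\partial_t$ is taken at fixed $x$, so that $|\partial_t\chi_K|\lesssim|\dot Z|$.
By \eqref{eq:hardy}, the second term is at most $\frac12\int\chi_Kf^2+CK^{-2}\cM$,
and the third is at most $CK^{-2}|\dot Z|\cM^{1/2}$.
The fourth is at most $C|\dot Z|\min\{\cM,K^{-4}\}\le CK^{-2}|\dot Z|\cM^{1/2}$.
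Hence, for large $K$,
\[
	\dot{\mathcal E}\le-\frac14\int\chi_Kf^2+CK^{-2}\cM .
\]
Set $\Psi:=\log\ell-8C_0\mathcal E$, and fix $K$ so large that \eqref{eq:m1} holds and
\[
	\dot\Psi\ge\frac c2\cM+C_0\|f\|^2_{L^2(B_{K_1})}.
\]
Then \eqref{eq:m2} follows from \eqref{eq:elldot}, and \eqref{eq:m3} from \eqref{eq:cap}.
The last assertion follows by dominated convergence.
\end{proof}

We shall apply Proposition \ref{pro:mod} near an approximate maximum of $u$.

\begin{lemma}\label{lem:wit}
There are $K_*\ge1$ and $\eta_*>0$ with the following property.
Let $u\in\cA$, $t_1\le t_0\le0$, $u(x_0,t_0)=\lambda_0^{-2}$ and $B=B(x_0,K_*\lambda_0)$. Assume that
\[
	u\le12\lambda_0^{-2}\ \mbox{ on }B\times[t_1-\lambda_0^2,t_0],\qquad
	\int_{t_1}^{t_0}\!\!\int_Bf^2\le\eta_* .
\]
Then:
\begin{itemize}
\item[(i)] if $t_0-t_1\ge\lambda_0^2$, there is a track on $[t_1,t_0]$ with
$\lambda_0\le\lambda\le C\lambda_0$ and $|\xi-x_0|\le C\lambda_0$;
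\item[(ii)] $\sup_Bu(t)\ge c\lambda_0^{-2}$ for $t_1\le t\le t_0$;
\item[(iii)] for every interval $J\subset[t_1,t_0]$ and every $\rho\ge K_*\lambda_0$,
\[
	\int_J\inf_{B(x_0,\rho)}u\,dt\le C\big(1+\lambda_0^2\rho^{-4}|J|\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Rescale so that $x_0=0$ and $\lambda_0=1$. First let $t_0-t_1\ge1$, and let $L\ge1$ be given.
Suppose that $t\in[t_1,t_0]$ and $\sup_{B_L}u(t)\ge1/L$.
If $K_*$ is large and $\eta_*$ is small, then $u(t)$ is as close as we wish to a bubble,
in $C^1$ on any prescribed ball. Otherwise we pass to the limit on unit time intervals
in $[t_1,t_0]$ containing $t$, and obtain a nonzero steady state that is not a bubble,
contrary to \cite{CGS89}.

At $t=t_0$ this bubble is close to $1$ at the origin, so its parameters satisfy $\lambda,|\xi|\le6$.
By (T1) we can start a track there and continue it backward.
Along it, \eqref{eq:m4} gives $\lambda,|\xi|\le C$, and $u\le12$ gives $\lambda\ge1$.
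Thus $\sup_{B_L}u(t)\ge1/L$ for an absolute constant $L$.
By the first paragraph and (T2), the inequality in \eqref{eq:track} stays strict, and the track reaches $t_1$.
This proves (i) and (ii). As $\Psi$ is bounded, (iii) follows by integrating \eqref{eq:m3} with radius $\rho/2$.

If $t_0-t_1<1$, then (iii) is trivial. Also $\partial_tu\le\Delta u+12u$ on $B\times[t_1,t_0]$, so the maximum principle gives
$1\le e^{12}\sup_Bu(t)+\frac12$ when $K_*$ is large. This is (ii).
\end{proof}

\section{Finiteness of the dissipation}\label{sec:diss}
The aim of this section is the following estimate.

\begin{proposition}\label{pro:diss}
Every $u\in\cA$ satisfies $\int_{-\infty}^0\int_{\R^6}f^2\,dxdt\le C$.
\end{proposition}

Let $0<\delta\le14$, $\alpha:=\delta/2$ and $a:=2^{-\delta}$. For dyadic $\mu$ and $u\in\cA$, set
\[
	\cL_\mu(t):=(1-a)\sum_{i\ge0}a^i\Theta_{2^i\mu}[u(t)].
\]
All terms are nonnegative, and
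\begin{equation}\label{eq:rec}
	(1-a)\Theta_\mu[u(t)]=\cL_\mu(t)-a\cL_{2\mu}(t).
\end{equation}
The associated weights are
\[
	\phi:=(1-a)\sum_{i\ge0}a^iG_{2^i\mu},\qquad\phi_1:=(1-a)\sum_{i\ge0}a^i(2^i\mu)^{-2}G_{2^i\mu}.
\]
With $\varrho:=\mu+|x|$, and uniformly in $\delta$,
\begin{equation}\label{eq:phi}
	c\Big(\frac\mu\varrho\Big)^\delta\le\phi\le C\Big(\frac\mu\varrho\Big)^\delta,\qquad
	\varrho^2\phi_1+\sum_{k=1}^3\varrho^k|\nabla^k\phi|\le C\delta\phi .
\end{equation}
We put $D(t):=\int\phi f^2$.
The next three lemmas assume that, for some $N\ge1$,
\begin{equation}\label{eq:H}
	\cL_r(0)\le N(r/\mu)^\alpha\quad\mbox{ for all elements of $\cA$ and all dyadic }r\ge\mu .
\end{equation}
By the invariance of $\cA$, the same bound holds at all times and all centers.
Lemma \ref{lem:lower} then gives, for dyadic $r\ge\mu$,
\begin{equation}\label{eq:L3}
	\int_{B(x_0,r)}u^3\lesssim N(r/\mu)^\alpha+\big(r\|f\|_{L^2(B(x_0,4r))}\big)^{3/2}.
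\end{equation}

\begin{lemma}\label{lem:inner}
There are absolute constants $R,N_0\ge1$ such that \eqref{eq:H}, $N\ge N_0$ and $\Theta_\mu[u(t)]\ge N/4$ imply
\[
	N\le\int_{B_{R\mu}}u(t)^3+C\mu^2D(t).
\]
\end{lemma}

\begin{proof}
Work in units where $\mu=1$. Cover $\R^6$ by unit balls $B(x_j,1)$ with centers on a lattice,
and put $F_j=\|f\|_{L^2(B(x_j,4))}$. By \eqref{eq:L2} and \eqref{eq:L3},
\[
	\int_{B(x_j,1)}(u^2+u|f|)\lesssim1+F_j^2,\qquad\int_{B(x_j,1)}u^3\lesssim N+F_j^2 .
\]
Insert these bounds into \eqref{eq:Theta}, and use $G_1+|\Delta G_1|\lesssim e^{-2|x|}$ and $e^{-|x|}\lesssim\phi$. We get
\[
	\Theta_1[u(t)]\le\frac16\int_{B_R}u^3+Ce^{-R}N+C+CD .
\]
Choose $R$ and $N_0$ so that $Ce^{-R}N+C\le N/12$.
\end{proof}

Fix a smooth positive function $\Gamma_1$ equal to $|x|^{-1}$ for $|x|\ge1$, and define
\[
	\Gamma:=\mu^{-4}\Gamma_1(x/\mu)^{4+\alpha},\qquad\cP_\mu(t):=\int\Gamma u,\qquad
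	\bar u(t):=\mu^{-6}\int_{B_{2R\mu}}u .
\]
By \eqref{eq:L1},
\begin{equation}\label{eq:P}
	\bar u\le C\mu^{-2},\qquad0\le\cP_\mu\le C/\delta,\qquad\cP_{2\mu}\le2^\alpha\cP_\mu+C\le\cP_\mu+C .
\end{equation}

\begin{lemma}\label{lem:ledger}
Assume \eqref{eq:H}, and put $\kappa:=\delta N^{\gamma/2}+\delta^2N^\gamma$.
There is an absolute constant $C_1$ such that, for $u\in\cA$ and $t\le0$,
\[
	(\cL_\mu-C_1\kappa\cP_\mu)(0)+\frac12\int_t^0D
	\le(\cL_\mu-C_1\kappa\cP_\mu)(t)+C\kappa\int_t^0\bar u .
\]
\end{lemma}

\begin{proof}
Differentiating term by term, which we justify at the end, we have
\begin{equation}\label{eq:Ldot}
	\dot\cL_\mu=-D-\int f\nabla\phi\cdot\nabla u+\int\phi_1uf .
\end{equation}
By \eqref{eq:phi}, the last term is at most $\frac14D+C\delta^2\int\Gamma u^2$.

Cover $\R^6$ by balls $B(x_j,r_j)$ with dyadic $r_j\ge\mu$, such that the balls $B_j^*=B(x_j,16r_j)$
have bounded overlap and $\varrho$ is comparable to $r_j$ on $B_j^*$.
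A partition of unity gives $\nabla\phi=\sum_jX_j$, where $X_j$ is supported in $B(x_j,r_j)$ and
$|\nabla^kX_j|\lesssim\delta\phi(x_j)r_j^{-1-k}$ for $k\le2$.
Rescale so that $r_j=1$. Let $F=\|f\|_{L^2(B_j^*)}$ and $N_j=N(r_j/\mu)^\alpha$,
and let $M,P$ be as in Proposition \ref{pro:flux}.
By \eqref{eq:L2} and \eqref{eq:L3}, $M^2\lesssim1+F$ and $P\lesssim N_j+F^{3/2}$.
Since $\frac{3\gamma}4+\frac32<2$, the quantity $F^{3\gamma/4}(MF+M^2)$ is $o(F^2)$ as $F\to\infty$.
So Proposition \ref{pro:flux} holds with $N_j$ in place of $P$, and Young's inequality gives
\[
	\Big|\int fX_j\cdot\nabla u\Big|
	\le\phi(x_j)\Big(C\epsilon F^2+C_\epsilon\big(\delta N_j^{\gamma/2}+\delta^2N_j^\gamma\big)M^2\Big).
\]
Scale back and sum over $j$, noting that $\phi(x_j)(r_j/\mu)^{\alpha\gamma}r_j^{-4}\lesssim\Gamma$ on $B_j^*$.
With $\epsilon$ a small absolute constant, we obtain
\[
	\dot\cL_\mu\le-\frac12D+C_1\kappa\int\Gamma u^2 .
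\]
Since $\Delta\Gamma\ge0$ outside $B_\mu$, we have
$\int\Gamma u^2=\dot\cP_\mu-\int u\Delta\Gamma\le\dot\cP_\mu+C\bar u$.
This proves the inequality.

For $\delta=14$ the series in \eqref{eq:Ldot} converge because $u$ and its derivatives are bounded.
For other $\delta$, allow constants to depend on $\delta$ and $N$.
Then \eqref{eq:H} gives $\Theta_r\le Cr^\alpha$ on $\cA$, so \eqref{eq:H} holds with
$(14,r,Cr^\alpha)$ in place of $(\delta,\mu,N)$.
The case $\delta=14$, together with \eqref{eq:test}, \eqref{eq:L2} and \eqref{eq:L3}, yields
\[
	\int_{-r^2}^0\int_{B(x_0,r)}\big(f^2+r^{-2}|\nabla u|^2+r^{-4}u^2\big)\le Cr^\alpha .
\]
As $\alpha<\delta$, the series in \eqref{eq:Ldot} converge in $L^1_{\rm loc}$ in time.
\end{proof}

The next lemma uses the expansion of a bubble to bound the error term in Lemma \ref{lem:ledger}.
Put $\sigma_0:=4K_*^2$.

\begin{lemma}\label{lem:stage}
After enlarging $N_0$, the following holds. Assume \eqref{eq:H} with $N\ge N_0$.
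Let $u\in\cA$, let $I\subset(-\infty,0]$ be a compact interval and let $\sigma\ge\mu^{-2}$. Suppose that
\[
	\Theta_\mu[u(t)]\ge\frac N4,\qquad\int_{B_{R\mu}\cap\{u>\sigma\}}u(t)^3\le\frac N2\quad\mbox{ for }t\in I,
\]
and that one of the following conditions holds:
\begin{itemize}
\item[(a)] $\sigma\le12\sigma_0\mu^{-2}$ or $|I|\le\mu^2$;
\item[(b)] the assumptions of Lemma \ref{lem:wit} hold with $x_0\in B_{2R\mu}$, $\lambda_0^2\le12/\sigma$
and $|I\setminus[t_1,t_0]|\le\mu^2$.
\end{itemize}
Then, with an absolute constant $C_2$,
\[
	\int_I\bar u+\frac{|I|}{\sigma\mu^4}\le C_2\Big(1+\frac1N\int_ID\Big).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:s1}
	\int_I\bar u\lesssim1+\frac{|I|}{\sigma\mu^4}.
\end{equation}
In case (a) this follows from \eqref{eq:P}. If (a) fails and (b) holds, then $K_*\lambda_0\le\mu$.
Comparison with the heat equation gives $\bar u(t)\lesssim\inf_{B(x_0,\mu)}u(t+\mu^2)$.
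We apply Lemma \ref{lem:wit}(iii) with $\rho=\mu$ and $J=I\cap[t_1,t_0]$.
The times $t\in I$ with $t+\mu^2\notin J$ have measure at most $2\mu^2$, and for them we use \eqref{eq:P}.

Next, testing the equation with a cutoff and using \eqref{eq:L1}, we get
\[
	\int_I\int_{B_{R\mu}}u^2\lesssim\mu^4\Big(1+\int_I\bar u\Big).
\]
By Lemma \ref{lem:inner}, $N/2\le\sigma\int_{B_{R\mu}}u^2+C\mu^2D$ on $I$. Since $\mu^2\le\sigma\mu^4$,
\[
	\frac{|I|}{\sigma\mu^4}\lesssim\frac1N\Big(1+\int_I\bar u+\int_ID\Big).
\]
Combine this with \eqref{eq:s1} and take $N_0$ large.
\end{proof}

We now apply these lemmas to extremal solutions. The first application gives logarithmic growth.

\begin{lemma}\label{lem:log}
We have $\Theta_r[u(0)]\le C(\log2r)^{7/2}$ for all $u\in\cA$ and all dyadic $r$.
\end{lemma}

\begin{proof}
Take $\delta=14$. Since $\cL_\mu\lesssim\mu^6$ and $\cA$ is compact, there are $u\in\cA$ and a dyadic $\mu\ge r$
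that maximize $\mu^{-7}\cL_\mu(0)$ among all such pairs. Put $N:=\cL_\mu(0)$ and $b:=\log2\mu$.
It suffices to prove $N\le Cb^{7/2}$, because then, on all of $\cA$,
\[
	(1-a)\Theta_r\le\cL_r\le C(r/\mu)^7(\log2\mu)^{7/2}\le C(\log2r)^{7/2}.
\]

Let $A\ge1$ be an absolute constant chosen below. Suppose that $N\ge A_1b^{7/2}$, with $A_1$ large depending on $A$.
Then \eqref{eq:H} holds. Let $T>0$ satisfy $\int_{-T}^0\bar u\le Ab$.
By Lemma \ref{lem:ledger} and $\cL_\mu(t)\le N$, we have for $-T\le t\le0$
\begin{equation}\label{eq:small}
	N-\cL_\mu(t)+\int_{-T}^0D\le CAN^\gamma b\le CAA_1^{-4/7}\frac Nb .
\end{equation}
Since $a\cL_{2\mu}(t)\le2^{-7}N$, \eqref{eq:rec} gives $\Theta_\mu[u(t)]\ge N/4$ on $[-T,0]$.

Define a measure on $B_{2R\mu}$ by $\nu(E):=\int_{-T}^0\int_Ef^2$. Its total mass is at most $C\int_{-T}^0D$.
Call $(x,t)\in\R^6\times[-T,0]$ \emph{light} if the ball $B(x,2K_*u(x,t)^{-1/2})$ lies in $B_{2R\mu}$
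and has $\nu$-measure at most $\eta_*$.
Let $S(t)$ be the larger of $\sigma_0\mu^{-2}$ and the supremum of $u$ over light points with time in $[t,0]$.
This function is nonincreasing.

Suppose that $x\in B_{R\mu}$ and $u(x,t)>S(t)$. The ball above lies in $B_{2R\mu}$,
so its $\nu$-measure exceeds $\eta_*$.
By Fubini's theorem, the set of such $x$ with $\lambda/2<u(x,t)^{-1/2}\le\lambda$
has volume at most $C\lambda^6\int_{-T}^0D$.
As $\mu^{-2}\le u(x,t)\le1$, at most $Cb$ dyadic values of $\lambda$ occur. By \eqref{eq:small},
\[
	\int_{B_{R\mu}\cap\{u>S(t)\}}u(t)^3\le Cb\int_{-T}^0D\le\frac N2 .
\]

For $j\ge1$ put $\sigma=4^j\sigma_0\mu^{-2}$ and $I_j:=\{t\in[-T,0]:\sigma/4\le S(t)<\sigma\}$.
These intervals partition $[-T,0]$, and at most $Cb$ of them are nonempty.
We check that Lemma \ref{lem:stage} applies to every $I=[t',t'']\subset I_j$.
If $j=1$ or $|I|\le\mu^2$, then (a) holds.
Otherwise there is a light point $(x_0,t_0)$ with $t_0\ge t''$ and $\lambda_0^{-2}:=u(x_0,t_0)\ge\sigma/8$.
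If $u>8\lambda_0^{-2}$ at some point of $B(x_0,K_*\lambda_0)\times[t',t_0]$,
then the ball of that point is contained in $B(x_0,2K_*\lambda_0)$.
That point would be light, contrary to $S(t')<\sigma$.
Hence (b) holds with $t_1=t'+\lambda_0^2$.

Summing over $j$ and using $\int_{-T}^0D\le N$, we get $\int_{-T}^0\bar u\le C_3b$ with an absolute constant $C_3$.
We also get a bound for $T$ that depends only on $\mu$.
So there is a largest admissible $T$, and for it $\int_{-T}^0\bar u=Ab$.
This is a contradiction if $A=2C_3$.
\end{proof}

The second application removes the logarithm.
We add to $\cL_\mu$ a small term that increases when the most concentrated bubble shrinks.

\begin{lemma}\label{lem:bdd}
There are $\Phi_0\ge2$ and $\delta_0\in(0,1)$ such that, for $0<\delta\le\delta_0$,
\[
	\Phi:=\sup\{\mu^{-\alpha}\cL_\mu(0):u\in\cA,\ \mu\mbox{ dyadic}\}\le\Phi_0 .
\]
\end{lemma}

\begin{proof}
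By Lemma \ref{lem:log},
\begin{equation}\label{eq:Llog}
	\cL_\mu\le C(\log2\mu+\delta^{-1})^{7/2}.
\end{equation}
So $\Phi<\infty$. Suppose that $\Phi>\Phi_0$.
For every dyadic $\mu$, \eqref{eq:H} holds with $N_\mu:=\Phi\mu^\alpha$,
and $\log2\mu\lesssim\delta^{-1}\log N_\mu$. Let $\kappa_\mu$ be the corresponding value of $\kappa$. Define
\begin{gather*}
	\omega_\mu(x):=\Big(1-\frac{|x|}{2R\mu}\Big)_+^2,\qquad S_\mu(t):=\max_xu\,\omega_\mu,\qquad
	\ell_\mu(t):=\log\max\{\sigma_0,\mu^2S_\mu(t)\},\\
	\cW_\mu:=A'\ell_\mu-C_1\cP_\mu,\qquad\cV_\mu:=\cL_\mu+\kappa_\mu\cW_\mu ,
\end{gather*}
where $A'\ge1$ is an absolute constant chosen below.
Let $o(1)$ denote quantities that tend to $0$ as $\Phi_0\to\infty$, uniformly in all other parameters.
Since $\kappa_\mu\le2\delta N_\mu^\gamma$ and $|\cW_\mu|\lesssim A'\delta^{-1}\log N_\mu$,
\begin{equation}\label{eq:o}
	\kappa_\mu|\cW_\mu|=o(1)N_\mu,\qquad A'\kappa_\mu=o(1)\delta N_\mu .
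\end{equation}
By \eqref{eq:Llog} and compactness, some pair $(u,\mu)$ maximizes $\mu^{-\alpha}\cV_\mu(0)$.
We fix this pair and write $N,\kappa,\omega,S,\ell$ without the index $\mu$.
Both $\cV_\mu(0)$ and $\cL_\mu(0)$ equal $(1+o(1))N$.
So \eqref{eq:Llog} gives $N\lesssim(\delta^{-1}\log N)^{7/2}$. Hence $N\lesssim\delta^{-4}$ and
\begin{equation}\label{eq:kappa}
	\kappa\le C\delta^{1/7}.
\end{equation}

Put $A:=4C_2$, and let $T>0$ satisfy $\int_{-T}^0\bar u\le A$.
By \eqref{eq:P}, $\int_{-T-\mu^2}^0\bar u\le A+C$.
We can therefore fix $A'$ so that Lemma \ref{lem:ledger} and maximality give
\begin{equation}\label{eq:V}
	0\ge\cV_\mu(t)-\cV_\mu(0)\ge\frac12\int_t^0D+A'\kappa\big(\ell(t)-\ell(0)-1\big)
\end{equation}
for $-T-\mu^2\le t\le0$. In particular, $\ell(t)\le\ell(0)+1$ for these $t$.
Put $\sigma:=12\max\{\sigma_0\mu^{-2},S(0)\}$.
Since $\omega\ge1/4$ on $B_{R\mu}$ and $4e<12$, we have $u\le\sigma$ on $B_{R\mu}\times[-T,0]$.

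We claim that $I=[-T,0]$ satisfies (a) or (b) in Lemma \ref{lem:stage}, and that
\begin{equation}\label{eq:ell}
	\ell(t)\ge\ell(0)-C\quad\mbox{ for }t\in I.
\end{equation}
This is clear if $\mu^2S(0)\le\sigma_0$.
Otherwise let $x_0$ be a maximum point of $u(\cdot,0)\omega$, and put $\lambda_0^{-2}:=u(x_0,0)\ge\sigma/12$. Then
\[
	2R\mu-|x_0|=2R\mu S(0)^{1/2}\lambda_0\ge2K_*\lambda_0 ,
\]
so $\omega\ge\omega(x_0)/4$ on $B=B(x_0,K_*\lambda_0)$.
Hence $u\le12\lambda_0^{-2}$ on $B\times[-T-\mu^2,0]$. Also $\lambda_0\le\mu$.
As long as $t\in I$ and $\int_t^0\int_Bf^2\le\eta_*$, Lemma \ref{lem:wit}(ii) gives $S(t)\ge cS(0)$.
Then \eqref{eq:V} and \eqref{eq:kappa} give
\[
	\int_t^0\!\!\int_Bf^2\le CA'\kappa\le\frac{\eta_*}2,
\]
provided $\delta_0$ is small. By continuity these bounds hold on all of $I$, and the claim follows.

By \eqref{eq:V} and \eqref{eq:ell}, we have $\int_ID\le CA'\kappa\le N$ and
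$\cV_\mu(t)\ge\cV_\mu(0)-CA'\kappa$ on $I$.
By maximality, $\cV_{2\mu}(t)\le2^\alpha\cV_\mu(0)$.
Moreover, $\ell_{2\mu}\ge\ell_\mu$ and \eqref{eq:P} give $\cW_{2\mu}\ge\cW_\mu-C$,
and $|a\kappa_{2\mu}-\kappa|\le C\delta\kappa$. Using \eqref{eq:rec} and \eqref{eq:o}, we find on $I$
\begin{align*}
	(1-a)\Theta_\mu[u(t)]&=\cV_\mu(t)-a\cV_{2\mu}(t)+a\kappa_{2\mu}\cW_{2\mu}(t)-\kappa\cW_\mu(t)\\
	&\ge(1-2^{-\alpha})\cV_\mu(0)-o(1)\delta N .
\end{align*}
As $(1-2^{-\alpha})/(1-a)\ge1/2$ and $1-a\ge c\delta$, this gives $\Theta_\mu[u(t)]\ge N/4$ for large $\Phi_0$.
Lemma \ref{lem:stage} now yields $\int_{-T}^0\bar u\le A/2$ and $T\le2C_2\sigma\mu^4$.
Taking the largest admissible $T$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:diss}]
By Lemma \ref{lem:bdd}, \eqref{eq:H} holds with $\mu=1$ and $N=\Phi_0$ for all $\delta\le\delta_0$.
In this case $\kappa\le C\delta$. Lemma \ref{lem:ledger}, \eqref{eq:phi} and \eqref{eq:P} give
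\[
	\int_t^0\!\!\int(1+|x|)^{-\delta}f^2\le C(1+\delta|t|).
\]
Let $\delta\to0$ and then $t\to-\infty$.
\end{proof}

\begin{remark}\label{rem:six}
The flux error in Lemma \ref{lem:ledger} is of the size of $\int u^2\varrho^{-4}$.
The background that makes a bubble expand is the potential of the nonlinearity,
which in dimension $n$ is of the size of $\int u^{p_S}\varrho^{2-n}$.
These two quantities coincide for $n=6$. For $n\ge7$ the second does not control the first.
Section \ref{sec:mod} also uses $U\in L^2$, which fails for $n=3,4$.
\end{remark}

\section{Proofs of the main theorems}\label{sec:main}
Let $E_*:=\frac16\int U^3$, which is the energy of a bubble.
We first describe the elements of $\cA$ near $t=-\infty$.

\begin{proposition}\label{pro:anc}
Let $u\in\cA$ be nonzero. Then $u(t)$ converges uniformly to a bubble as $t\to-\infty$, and
$\Theta_r[u(x_0+\cdot,t)]\le E_*$ for all $x_0\in\R^6$, $r>0$ and $t\le0$.
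\end{proposition}

\begin{proof}
\emph{Step 1: local convergence.}
By Proposition \ref{pro:diss}, there is $t_*\le0$ with $\int_{-\infty}^{t_*}\int f^2\le\eta_*$.
Take any $(x,t)$ with $t\le t_*$, and put $l=u(x,t)^{-1/2}$.
If $u>4l^{-2}$ at some point of $B(x,K_*l)\times(-\infty,t]$, move to that point and repeat.
Since $u\le1$, the process stops at a point $(x_0,t_0)$ with
\[
	\lambda_0:=u(x_0,t_0)^{-1/2}\le l,\qquad|x_0-x|\le2K_*l .
\]
There Lemma \ref{lem:wit} applies with every $t_1$, and it gives a track on $(-\infty,t_0]$.
The function $\Psi$ is monotone and bounded. By \eqref{eq:m2}, both $\Psi$ and $\Xi$ converge as $t\to-\infty$.

Every limit of $u(\cdot,t_k+\cdot)$ with $t_k\to-\infty$ is stationary and nonzero, hence a bubble.
By (T2), $\varepsilon\to0$ in $C^1_{\rm loc}$.
So $(\xi,\lambda)$ converges to some $(\xi_*,\lambda_*)$, and $u(t)\to U_{\xi_*,\lambda_*}$ locally uniformly.
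This limit does not depend on the starting point $(x,t)$.
Since $|\xi_*-x_0|\le C\lambda_0$, we conclude that
\begin{equation}\label{eq:decay}
	u(x,t)\le C|x-\xi_*|^{-2}\quad\mbox{ for }t\le t_* .
\end{equation}
In particular, the convergence is uniform.

\emph{Step 2: the exterior region.}
We claim that for every $\epsilon\in(0,1)$ there is $L$ such that
\begin{equation}\label{eq:ext}
	u(x,t)\le\epsilon|x|^{-2}\quad\mbox{ for }|x|\ge L,\ t\le-L .
\end{equation}
Otherwise there are $\rho_k=|x_k|\to\infty$ and $t_k\to-\infty$ with $u(x_k,t_k)>\epsilon\rho_k^{-2}$.
In this step constants may depend on $\epsilon$.
By \eqref{eq:decay} and interior estimates, $u\ge c\rho_k^{-2}$ on
$B(x_k,c\rho_k)\times[t_k-2c\rho_k^2,t_k]$.
Comparison with the heat equation gives $u\ge c'\rho_k^{-2}$ on $B_{2\rho_k}\times[t_k-c\rho_k^2,t_k]$.
By \eqref{eq:m3}, $\dot\Psi\ge c''\rho_k^{-2}$ on this time interval for large $k$.
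This contradicts the convergence of $\Psi$.

\emph{Step 3: the energy bound.}
We may assume $x_0=0$. By Proposition \ref{pro:diss}, there are $s_k\to-\infty$ with
$|s_k|\,\|f(s_k)\|_2^2\to0$. Put $r_k^2=r^2+t-s_k$ and $G=G_{r_k}$.
By \eqref{eq:GK}, $\Theta_r[u(t)]\le\Theta_{r_k}[u(s_k)]$.
We estimate the right-hand side by \eqref{eq:Theta}, evaluating all integrals at time $s_k$.
By \eqref{eq:ext}, $\int G^{1/2}u^2\lesssim L^6+\epsilon^2r_k^2$.
So $\int Gu|f|\to0$, and the last term of \eqref{eq:Theta} is at most $C\epsilon^2+o(1)$.

Let $\zeta$ be $G^{1/2}$ times a cutoff that vanishes on $B_L$ and equals $1$ outside $B_{2L}$.
Then $\int u^2|\nabla\zeta|^2\lesssim\epsilon^2$. By \eqref{eq:ext} and Hardy's inequality,
\[
	\int\zeta^2u^3\le\frac\epsilon4\int|\nabla(\zeta u)|^2
	=\frac\epsilon4\Big(\int\zeta^2u^3-\int\zeta^2uf+\int u^2|\nabla\zeta|^2\Big).
\]
Hence $\int\zeta^2u^3\le C\epsilon^2+o(1)$. By Step 1, $\limsup_k\frac16\int_{B_{2L}}u^3\le E_*$.
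Thus $\Theta_r[u(t)]\le E_*+C\epsilon^2$, and $\epsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By scaling we may assume $u\le1$. By Lemma \ref{lem:global}, every time shift of $u$ belongs to $\cA$.
Proposition \ref{pro:anc} gives the first assertion.

Suppose that $\|u(t)\|_\infty$ does not tend to $0$ as $t\to\infty$.
Then some translates of $u$, with time shifts tending to $\infty$, converge to a nonzero element of $\cA$.
Apply Proposition \ref{pro:anc} to this limit and use a diagonal argument.
We find $x_k$ and $t_k\to\infty$ such that $u(x_k+\cdot,t_k+\cdot)$ converges in $C^\infty_{\rm loc}$
to a stationary bubble. Use \eqref{eq:GK} on $[t,t_k]$ with center $x_k$, and let $T\to\infty$.
Fatou's lemma, Proposition \ref{pro:anc} and \eqref{eq:lower} give
\[
	\int_t^{t_k}\!\!\int f^2\le E_*-\frac16\int_{B(x_k,r)}u(t_k)^3
	+\int_{B(x_k,2r)}\big(u|f|+Cr^{-2}u^2\big)(t_k).
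\]
Let $k\to\infty$ and then $r\to\infty$. Since $U\in L^2$, the right-hand side tends to $0$.
So $f\equiv0$.
\end{proof}

The Liouville theorem implies that a bubble cannot be created at a late time.

\begin{lemma}\label{lem:birth}
Let $u_k$ be nonnegative solutions on $\R^6\times[-T_k,\infty)$ with $T_k\to\infty$.
Assume that $u_k\le1$ for $t\le0$ and $\inf_ku_k(0,0)>0$.
Then there are $T,L>0$ such that, along a subsequence, $u_k$ has a track on $[-T_k+T,-T]$ with
$\lambda+|\xi|\le L$.
\end{lemma}

\begin{proof}
A subsequence converges to a nonzero $u\in\cA$.
By Proposition \ref{pro:anc} and (T1), $u$ has a track on some interval $(-\infty,-T]$
with $\|\varepsilon\|_{C^1(B_K)}\le K^{-5}/2$.
For large $k$, start a track for $u_k$ at time $-T$ with nearby parameters.
Continue it backward to a maximal interval $[s_k,-T]\subset[-T_k+1,-T]$.
Along it, $\lambda+|\xi|\le L$ by \eqref{eq:m4}, and $\lambda\ge1$ since $u_k\le1$.
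If $s_k+T_k$ is bounded along a subsequence, we enlarge $T$ and are done.

Otherwise $s_k+T_k\to\infty$, and $\|\varepsilon\|_{C^1(B_K)}=K^{-5}$ at time $s_k$.
By (T1), the tracks converge to that of $u$ on compact intervals, so $s_k\to-\infty$.
A subsequence of $u_k(\cdot,s_k+\cdot)$ thus converges to a bounded entire solution.
Its supremum over $B_L$ is at least $L^{-2}$ at every $t\ge0$, so it is a bubble by Theorem \ref{thm:C}.
At time $0$, the limiting parameters satisfy \eqref{eq:track} with equality.
This contradicts (T2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
It suffices to treat $s=0$. If the theorem fails, then after scaling and translation
there are global solutions $u_k$ and times $T_k$ such that
\[
	\|u_k(0)\|_\infty\le\frac1k,\qquad u_k\le1\ \mbox{ on }\R^6\times[0,T_k],\qquad u_k(0,T_k)\ge\frac12 .
\]
Comparison with the ODE gives $\|u_k(t)\|_\infty\le(k-t)^{-1}$ for $t<k$, so $T_k\to\infty$.
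Lemma \ref{lem:birth}, applied to $u_k(\cdot,T_k+\cdot)$, gives $\|u_k(T)\|_\infty\ge L^{-2}$
along a subsequence, with fixed $T$ and $L$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A} and scaling, we may assume $u\le1$.
Then $u(t)\le e^te^{t\Delta}u_0$, so $u(x,t)\to0$ as $|x|\to\infty$ for each $t$.
Suppose that $\|u(t)\|_\infty$ does not tend to $0$.
Consider any sequence with $t_k\to\infty$ and $\inf_ku(x_k,t_k)>0$.
By Lemma \ref{lem:birth}, along a subsequence there are tracks on $[T,t_k-T]$ with
$\lambda+|\xi-x_k|\le L$.
At time $T$, this shows that $x_k$ is bounded along the subsequence. We draw two conclusions.
First, $u(x,t)\to0$ as $|x|\to\infty$ and $t\to\infty$ simultaneously.
Second, the supremum of $u(t)$ over a fixed ball is bounded below by a positive constant for $t\ge T$.

By Theorem \ref{thm:C}, every limit of $u(\cdot,t_k+\cdot)$ with $t_k\to\infty$ is therefore a bubble,
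with parameters in a fixed compact set.
By (T1), $u$ has a track for all large $t$, with bounded parameters and with $\varepsilon\to0$ in $C^1_{\rm loc}$.
The function $\Psi$ is nondecreasing and bounded.
By Proposition \ref{pro:mod}, $\Psi$, $\Xi$, $\lambda$ and $\xi$ converge.
Hence $u(t)$ converges uniformly to a bubble.

Finally, for large $t$, the bound $u\ge e^{t\Delta}u_0$ and \eqref{eq:m3} give
\[
	t^{-3}\int_{B_{\sqrt t}}u_0\lesssim\inf_{B(\xi(t),\sqrt t)}u(t)\lesssim\dot\Psi+\lambda^2t^{-2}.
\]
The right-hand side is integrable at infinity. By Fubini's theorem, $\int u_0(1+|x|)^{-4}dx<\infty$.
This completes the proof.
\end{proof}

\appendix
\section{Overview of the extremal argument}\label{sec:over}
This appendix summarizes Section \ref{sec:diss}. It contains no new claims.

\subsection{Strategy}
We choose an ancient solution and a radius $\mu$ for which the averaged energy is as large as possible
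relative to $\mu^\alpha$. We assume that its value $N$ is large, and follow the solution backward in time.

\subsubsection*{Step 1}
By maximality, the dissipation is bounded by the flux.
The flux is bounded by a small power of $N$ times $\int\bar u\,dt$ (Lemma \ref{lem:ledger}).

\subsubsection*{Step 2}
Maximality with respect to $\mu$ keeps energy comparable to $N$ inside $B_{R\mu}$ (Lemma \ref{lem:inner}).
Since $u\le1$, this energy produces a background $\bar u$ that is not integrable in time.

\subsubsection*{Step 3}
Since the dissipation is small, some bubble survives backward in time.
It shrinks at a rate comparable at least to $\bar u$, so $\int\bar u\,dt$ stays bounded (Lemma \ref{lem:stage}).
This contradicts Step 2.
In Lemma \ref{lem:log} a surviving bubble exists because there are many bubbles.
In Lemma \ref{lem:bdd} it exists because the flux is small in absolute terms.

\subsection{Order of the constants}
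The constants $K_1$, $K$, and then $K_*,\eta_*$ are fixed in Section \ref{sec:mod}.
Next come $R$, $C_1$, $N_0$ and $C_2$, which do not depend on $\delta$, $\mu$ or $N$.
In Lemma \ref{lem:log} we choose $A$ and then $A_1$.
In Lemma \ref{lem:bdd} we choose $A$, then $A'$, and finally $\Phi_0$ and $\delta_0$.
The exponent $\gamma$ must exceed $2/5$ for the positivity in Step 2 of Proposition \ref{pro:flux},
and it must be less than $1/2$ for $\kappa$ to be small in \eqref{eq:kappa}.

\end{document}
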